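# Reliable Quantum Cellular Automata in One Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gács showed that a one-dimensional cellular automaton can keep a bit of information although all of its transitions are noisy. We prove that a qubit can be kept as well. We construct a local quantum channel on a chain of finite-dimensional sites, the same at every site and in every step, that needs no outside control and has no noiseless part. Under any sufficiently weak local noise, which may be coherent and correlated, a ring of $N$ sites stores quantum information for a time exponential in a power of $N$. It also performs arbitrary quantum computations, and their protection costs a polylogarithmic factor. The lowest dimension in which this was known is two. The proof is self-contained. Its classical half is a new, short construction of a self-repairing hierarchy on the line. Time is discrete throughout.

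## 1 Introduction

A *quantum cellular automaton* is an array of identical finite-dimensional quantum systems, updated again and again by one local rule. We allow the rule to be dissipative, so it can discard entropy. We ask whether such an array, left to itself, can protect quantum information from noise.

The threshold theorem does not answer this question. A fault-tolerant circuit uses different gates at different places and times, and takes for granted that each is applied where and when it should be. In an automaton, the knowledge of place and time is stored in the cells, and decays like everything else. The difficulty is greatest in one dimension. There a burst of faults cuts the chain in two, and can leave between the parts a segment that looks flawless from the inside.

### 1.1 Historical remarks

Toom [22] gave a simple two-dimensional automaton that remembers a bit under noise. In one dimension this was achieved by Tsirelson [23] with a rule that varies in space and time, and by Gács [10] with a uniform rule. The paper [11], our starting point, adds continuous time and self-organization; see also [14]. In Gács's constructions, blocks of cells called *colonies* simulate the cells of a more reliable automaton, whose colonies do the same, and so on.

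Fault-tolerant quantum circuits on a line are due to Aharonov and Ben-Or [1] and Gottesman [13]; constant rate is obtained in [12]. As in Tsirelson's rule, their hierarchy is supplied by an external schedule. Among memories without a schedule, the standard example is the four-dimensional toric code [6]. Stabilizer Hamiltonians have no growing energy barrier in dimensions one and two [5], and a non-uniform thermal memory has been found in dimension three [4]. Balasubramanian, Davydova and Lake [3] gave a hard-wired local decoder for the planar toric code and asked for a quantum counterpart of Gács's automaton.

The closest result is that of Dünnweber, Styliaris and Trivedi [8]. They obtain a uniform fault-tolerant quantum automaton in two dimensions, in which a self-simulating control layer drives a concatenated code. The control layer is repaired by Toom's rule, which needs the second dimension. They pose the one-dimensional case as an open problem, suggesting that a code be embedded in Gács's automaton; see also [7]. We solve this problem.

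### 1.2 New features

**Dimension one.** The quantum code tolerates a failing control layer only if the failures are confined to sparse islands of controlled size, and the layer must deliver its instructions in real time. The main theorems of [11] do not give this information, so we build the control layer anew.

**No competition between colonies.** In [11], misaligned structures communicate and compete according to their strength. We ask much less of a simulated cell. Near a misaligned cell it may vanish or overlook its neighbors, provided that it invents nothing. It must work exactly only when no such cell is near. The first property suffices to make debris die out. After that, the second suffices to close the hole.

**Two simple simulations.** Each level of the hierarchy is split in two. One half corrects errors but enlarges the alphabet. The other shrinks the alphabet but corrects nothing.

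From [11] we take colonies, addresses and ages, hard-wired self-simulation, the acceptance of shifted colonies as cells, the recursive notion of damage, and the pattern of the attribution and trickle-down arguments. The fixed point is presented in the manner of [9]. The overall architecture is that of [8]. The quantum half uses level reduction and fault paths [2, 21], cat states [18], Reed–Muller codes [20] and round-robin gates [24].

### 1.3 Overview of the paper

- Sections 2 and 3 define the model and state the results.
- Section 4 introduces media, the interface between levels.
- Sections 5 and 6 give the two classical simulations.
- Section 7 constructs quantum gadgets that tolerate an island of faults.
- Section 8 assembles the hierarchy and proves the results.
- Section 9 lists some open problems.

## 2 Quantum cellular automata

### 2.1 Circuits and automata

**Definition 2.1 (Circuits).** Our *gates* are the identity, the reset (with Kraus operators $|0\rangle\langle0|$ and $|0\rangle\langle1|$), the Hadamard gate $H$, and $Z$, $CZ$, $CCZ$, SWAP. They act on consecutive qubits. A *label* names a gate and a position inside it; $\Gamma$ is the set of labels. To *execute* a row of labels is to apply every gate whose labels occur in the row in full and in order. These gates are disjoint. A *circuit* is a sequence of rows, each made up of complete gates.

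The gates $X$, CNOT and Toffoli are products of these.

**Definition 2.2 (Automaton).** Let $S$ be a finite set, $F:S^3\to S$ a transition function and $\lambda:S\to\Gamma$ a labeling. Each site of the ring $\mathbb Z_N$ carries the space $\mathbb C^S\otimes\mathbb C^2$, a *control register* and a qubit. One step of $\mathrm{QCA}(F,\lambda)$ measures the control registers, with result $\xi$, executes the row $\lambda(\xi(x))$, and replaces each $\xi(x)$ by $F(\xi(x-1),\xi(x),\xi(x+1))$. Its Kraus operators are $|F\xi\rangle\langle\xi|\otimes A$, where $A$ is a product of Kraus operators of the executed gates.

This is a translation-invariant channel of bounded range. With local ancillas it is a constant-depth circuit of local channels. The measurement is merely dephasing, and the control registers will be as noisy as the qubits.

### 2.2 Perturbation

We use the local noise model of [2, 21].

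**Definition 2.3 (Perturbation).** An *$\varepsilon$-perturbation* of $\tau$ steps of the automaton is a channel having an isometric dilation $V=\sum_E V_E$, where $E$ runs over the subsets of $\mathbb Z_N\times\{1,\dots,\tau\}$, such that:

(a) $V_E$ is a linear combination of operators $M_\tau A_\tau\cdots M_1A_1\otimes|v\rangle$. Here $A_t$ is a Kraus operator of one step, $M_t$ acts only on the sites $x$ with $(x,t)\in E$, and $v$ is a vector of the environment.

(b) $\bigl\|\sum_{E\supseteq I}V_E\bigr\|\le\varepsilon^{|I|}$ for every set $I$.

**Example 2.4.** The definition covers the following cases.

1. A random set $E$ of faults with $\Pr(E\supseteq I)\le\varepsilon^{2|I|}$, at which an adversary with quantum memory acts as it likes.
2. After each step, each site undergoes an arbitrary channel within diamond distance $\varepsilon^2$ of the identity. Such a channel has a dilation within $\varepsilon$ of a trivial one [15]; expand the product of these dilations.
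3. The same with noise channels on several sites. Suppose each touches at most $r$ sites, each point $(x,t)$ is touched by at most $r$ of them, and their dilations are within $\delta\le1$ of trivial ones. Expand the condition $E\supseteq I$ by inclusion–exclusion over the at most $r|I|$ channels touching $I$. Every term involves at least $|I|/r$ of them, so (b) holds with $\varepsilon=4^r\delta^{1/r}$.

## 3 Some results

The circuit to be protected is generated by an arbitrary classical automaton $G$.

**Theorem 3.1 (Reliable quantum computation in dimension 1).** *For every transition function $G$ with a labeling there are an automaton $\mathrm{QCA}(F,\lambda)$, integers $Q,U$ and a number $\varepsilon_0>0$ with the following property.*

*Let $n\ge8$ and $K\ge1$. Suppose that the labels of a trajectory of $G$ on $\mathbb Z_n$, at the times $0,\dots,L-1$, form a circuit without resets. Let $W$ be its unitary. Then there are an isometric encoding $\mathrm{Enc}$ of $n$ qubits into the ring of $N=nQ^K$ sites, and a decoding channel $\mathrm{Dec}$, such that every $\varepsilon$-perturbation $\mathcal V$ of $LU^K$ steps, with $\varepsilon\le\varepsilon_0$, satisfies*

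$$\bigl\|\mathrm{Dec}\circ\mathcal V\circ\mathrm{Enc}-W(\cdot)W^\dagger\bigr\|_\diamond\le16\,nL\,(\varepsilon/\varepsilon_0)^{2^K}. \tag{3.1}$$

*The encoding depends only on $K$ and the initial configuration of $G$, and the decoding only on $K$ and $n$.*

**Corollary 3.2 (Remembering qubits).** *There are a one-dimensional quantum cellular automaton and constants $Q$, $\alpha>0$, $\varepsilon_0>0$ with the following property. For $n\ge8$, $K\ge1$ and $\varepsilon\le\varepsilon_0$, one can encode $n$ qubits in the ring of $N=nQ^K$ sites so that, after any $\varepsilon$-perturbation of any number $\tau$ of steps, they can be recovered with error at most*

$$16\,n\tau\,(\varepsilon/\varepsilon_0)^{(N/n)^\alpha}.$$

*Proof.* Give all states of $G$ the identity label and put $\alpha=1/\log_2Q$. If $\tau$ is not a multiple of $U^K$, let the decoder first run the missing steps without noise. ∎

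Thus, for any $\delta>0$, a ring can hold about $N^{1-\delta}$ qubits for a time exponential in a power of $N$. A computation does not even need an entangled initial state.

**Corollary 3.3 (Classical start).** *Suppose that the circuit in Theorem 3.1 consists instead of three rows of resets, followed by a circuit without resets whose unitary is $W$. Initialize the control registers as before, and the qubits arbitrarily. Then the decoded output differs from $W|0\cdots0\rangle$, in trace norm, by at most the right side of (3.1).*

We may let $G$ simulate a Turing machine that reads the description of a circuit and issues its gates one by one. Since $H$ and Toffoli are universal [17], a single automaton then performs all quantum computations. For $\varepsilon\le\varepsilon_0/2$, error $\delta$ is reached with $2^K=O(\log(nL/\delta))$. The factors $Q^K$ and $U^K$ are then polylogarithmic in $nL/\delta$.

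## 4 Media

Faults can produce colonies that are in good order but shifted, in space or in time, against the original ones. So we let simulated cells sit at arbitrary points.

**Definition 4.1 (Medium).** A *rule* is a transition function $F$ on a finite set $S$ with two distinguished states, $\bot$ (*vacant*) and $e$, such that $F(\bot,\bot,\bot)=\bot$ and $F(e,e,e)=e$. A *medium* for $F$ with *mesh* $(B,T)$ is any map $\eta:\mathbb Z^2\to S$. Its *unit* is $B$ in space and $T$ in time. A point $p=(x,t)$ is a *cell* if $\eta(p)\ne\bot$. The *parents*, the *class* and the *window* of $p$ are

$$p_j=(x+jB,\,t-T)\quad(j=-1,0,1),\qquad p+(B\mathbb Z\times T\mathbb Z),$$

$$\mathrm{Win}(p)=[x-50B,\,x+50B]\times[t-50T,\,t].$$

**Definition 4.2 (Lawful points).** The point $p$

- *obeys* $F$ if $\eta(p)=F(\eta(p_{-1}),\eta(p_0),\eta(p_1))$;
- is *sound* if $\eta(p)=\bot$, or $\eta(p)=F(a_{-1},a_0,a_1)$ for some $a_j\in\{\eta(p_j),\bot\}$;
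- is *clean* if all cells of $\mathrm{Win}(p)$ earlier than $p$ belong to the class of $p$;
- is *lawful* if it is sound and, in case it is clean, obeys $F$.

A medium is *perfect* if its cells are exactly the points of $B\mathbb Z\times T\mathbb Z$ and they all obey $F$.

**Definition 4.3 (Simulation).** A *simulation* of a rule $F^*$ by a rule $F$, with colony size $Q$ and work period $U$, has two parts. The *decoding* turns a medium $\eta$ for $F$ with mesh $(B,T)$ into a medium $\eta^*$ for $F^*$ with mesh $(QB,UT)$. The value $\eta^*(p)$ depends only on $\eta$ at the points $p+(iB,0)$, $0\le i<Q$, the *colony at $p$*. The *expansion* turns a perfect medium $\zeta^*$ for $F^*$ into a perfect medium $\zeta$ for $F$ that decodes to $\zeta^*$. We call the objects of $\eta$ *small* and those of $\eta^*$ *big*, and write $\mathrm{Win}^*$ for big windows.

The simulation is *faithful* if the following hold whenever $\mathrm{Win}^*(p)$ contains no unlawful point of $\eta$:

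(a) $p$ is lawful in $\eta^*$.

(b) If $\eta^*$ agrees with a perfect medium $\zeta^*$ on $\mathrm{Win}^*(p)$, then $\eta(p)=\zeta(p)$.

It is *correcting* if, moreover, (a) holds whenever the unlawful points of $\eta$ in $\mathrm{Win}^*(p)$ fit into a rectangle of size $150B\times150T$.

Our two simulating rules have a common format. Their non-vacant states are *inert* or *active*, and $e$ is inert. The inert states will serve at the top of the hierarchy. Three inert arguments give an inert value. Any other triple containing an inert state gives $\bot$.

An active state has an *address* in $\mathbb Z_Q$ and an *age* in $\mathbb Z_U$. A triple without inert states is *compatible* if its non-vacant members have equal ages and their addresses fit three consecutive sites. Incompatible triples give $\bot$. A compatible triple gives $\bot$, or an active state with the address of the middle site and the next age. So we need to describe the rules only on compatible triples.

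The *phase* of an active cell $z$ with address $i$ and age $a$ is the big class of $z-(iB,aT)$. A sound active cell has the phase of every parent it uses.

## 5 Compression

The first simulation replaces a large alphabet by a small one. It has $Q=q$ and $U=q^2$, for a large parameter $q$.

Let $F^*$ be a rule with a labeling $\lambda^*$, whose states have binary names of a common length $O(\log q)$. Suppose that a program $\pi$, given $q$, recognizes these names and computes $F^*$ and $\lambda^*$, in time polynomial in $\log q$. The *codeword* of a state $s\ne\bot$ has $q$ symbols. Its $i$th symbol is the pair formed by $\lambda^*(s)$ and the $i$th bit of the name of $s$, padded with zeros.

**The rule $\mathrm{Com}(F^*)$.** The only inert state is $e$. An active state has fields Left, Info and Right, each holding a symbol or a blank, and a field Work. The work period has two parts.

- *Transport* (the first $q$ steps). A site keeps its Info, and copies Left from its left neighbor and Right from its right neighbor. Vacant sites supply blanks. The new state is vacant if all three fields are blank. Work stays empty.
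- *Computation* (the other steps). The new state is vacant unless the site and its neighbors within the colony are all cells. The three fields are kept. In the first of these steps, the rule writes $\pi$ and $q$ on the Work track. Then a fixed Turing machine runs on this track, inside the colony. It reads each of the three other tracks as the state whose codeword it is, or as $\bot$ if it is not a codeword. Using $\pi$, it computes the value $s$ of $F^*$ on these states. In the last step every cell puts its symbol of the codeword of $s$ into all three fields and empties Work. If $s=\bot$, it becomes vacant instead.

The machine needs $O(q)$ steps for scanning and writing, and polylogarithmic time and space for $\pi$. So it finishes in time when $q$ is large.

We put $\eta^*(p)=s$ if the colony at $p$ holds the codeword of $s$ in the form just described, with age $0$ and addresses $0,\dots,q-1$. We put $\eta^*(p)=e$ also if $\eta(p)$ is inert, and $\eta^*(p)=\bot$ otherwise. The expansion writes the codewords at the start of each work period and lets the rule run.

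**Lemma 5.1 (Compression).** *This simulation is faithful.*

*Proof.* Assume that $\mathrm{Win}^*(p)$ contains no unlawful small point. All arguments take place in this window.

*Cells of age $0$.* Consider an active cell of age $0$, and let $p'$ be the base of its colony. By soundness, all its ancestors within the colony, back to age $q$, are cells with the proper addresses and ages. They include the whole colony at age $q$. Hence its symbol is the result of a true run of the machine on that row. A non-blank symbol in that row can only have been copied from the colony at the corresponding big parent $p'_j$. So the cell carries its symbol of the codeword of

$$F^*(a_{-1},a_0,a_1)\ne\bot,\qquad a_j\in\{\eta^*(p'_j),\bot\}, \tag{5.1}$$

and the $a_j$ are the same for all cells of the colony.

*Soundness.* If the colony at $p$ holds a codeword, then $p$ is sound by (5.1). If $\eta(p)$ is inert, then so is every point reached from $p$ by a chain of small parents. These points include the three big parents, since $U\ge Q$. As $F^*(e,e,e)=e$, again $p$ is sound.

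*Attribution.* An active cell can be traced back to a cell of age $0$ at most $q$ columns away, by following a non-blank field during transport. By (5.1) there is then an earlier big cell of the same phase within three big units. An inert cell $z$ makes both $z-(0,UT)$ and $z-(B,UT)$ big cells, and their classes differ.

Suppose now that all big cells of $\mathrm{Win}^*(p)$ earlier than $p$ have the same class $\varphi$. By attribution, all small cells within 40 big units of $p$, and not later than $p$, are active with phase $\varphi$. So within 30 big units the points of their small class are clean, and obey the rule with compatible arguments.

*Obedience.* Let $p$ be clean, so that $\varphi$ is its class. If its parents are all vacant, then so is $p$, by soundness. Otherwise transport delivers the contents of the three parent colonies exactly, and a full codeword fills the colony with cells. The machine then computes $F^*$ of the three big parents. This proves (a).

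In the situation of (b), the colonies near $p$ agree with $\zeta$ at the start of the current work period. The rule is obeyed from then on, and there are no cells of other classes. Hence $\eta(p)=\zeta(p)$. ∎

## 6 Correction

The second simulation stores the whole big state in every small cell. Put

$$Q_0=10^6,\qquad m=200,\qquad \ell=4Q_0,\qquad U_0=13Q_0\ell.$$

The colony size is $Q_0$. The work period, of length $U_0$, consists of $13Q_0$ *rounds* of $\ell$ steps.

### 6.1 The rule

Let $F^*$ be any rule, with state set $S^*$. The inert states of $\mathrm{Cor}(F^*)$, and the transitions among them, may be chosen freely within the format of Section 4. An active state has fields Info, $\mathrm{Vote}_1$, $\mathrm{Vote}_2$, $\mathrm{Vote}_3$ with values in $S^*$. It also has fields $\mathrm{View}_j$ for $0<|j|\le2Q_0$, with values in $S^*\cup\{?\}$. We write $\mathrm{View}_0$ for Info.

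- **(R1)** In each step of a round but the last, a vacant site stays vacant, and a cell keeps its Info and its votes. For $j>0$ it copies $\mathrm{View}_{j-1}$ of its right neighbor into $\mathrm{View}_j$. For $j<0$ it copies $\mathrm{View}_{j+1}$ of its left neighbor. A vacant neighbor supplies "?".
- **(R2)** Call a cell *firm* if $\mathrm{View}_j\ne{?}$ for all $j$ in some interval of $m$ integers containing $0$. In the last step of a round, the new state is non-vacant exactly if one of the three arguments is firm. A surviving cell keeps its Info and votes, and a new cell gets $\bot$ in these fields. The views are reset to "?".
- **(R3)** At the end of round $4iQ_0$, for $i=1,2,3$, a surviving cell also sets $\mathrm{Vote}_i=F^*(a_{-1},a_0,a_1)$. Here $a_{-1},a_0,a_1$ are the non-vacant states that its view shows on at least three quarters of the left, own and right colony. Where there is no such state, $\bot$ is used.
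- **(R4)** At the end of the work period, (R2) is followed by one more action. If two votes are equal and non-vacant, their value becomes the Info and the votes are reset to $\bot$. Otherwise the site becomes vacant.

So short runs of cells die, long runs grow by one site per round, and no cell outlives its work period unless it is voted in.

We put $\eta^*(p)=s\ne\bot$ if more than half of the sites of the colony at $p$ are cells with the proper address, age $0$ and Info $s$. We put $\eta^*(p)=e$ also if more than half of them are inert, and $\eta^*(p)=\bot$ otherwise. The expansion fills each colony with the big state at the start of each work period, with votes and views reset, and lets the rule run.

### 6.2 Attribution and healing

**Lemma 6.1 (Correction).** *This simulation is correcting.*

*Proof.* Distances are in small units unless we say otherwise. Suppose that the unlawful small points of $\mathrm{Win}^*(p)$ fit into a $150\times150$ rectangle, the *island*. A point is *near* if it is within 15 big units of $p$ and not later than $p$. All arguments below stay inside $\mathrm{Win}^*(p)$.

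In any small class, the island meets a set $J$ of at most 151 consecutive columns. We count to a round the times after its start, up to and including its end. In any phase, the island meets at most two rounds, which are consecutive; call them *spoiled*. Let $Y$ be the rectangle that begins with the island, lasts $3\ell$ steps, and extends 4 columns beyond it on each side. If there are no unlawful points, all these sets are empty.

**Step 1: consequences of soundness.** Among the cells of one phase, the rules give the following.

- **(S1)** Outside $J$, and anywhere in an unspoiled round, a cell in mid-round was present at the start of the round, with the same Info and votes.
- **(S2)** In an unspoiled round, an entry $\mathrm{View}_j\ne{?}$ used in the last step is the Info that the cell $j$ columns away had at the start. Indeed, the entry was passed along during the preceding $|j|<\ell-1$ steps, and (S1) applies. In particular, a cell at the end of such a round is within one column of a run of $m$ cells at its start.
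- **(S3)** A cell at the end of a spoiled round, at distance at least 2 from $J$, is within one column of a cell at its start.

**Step 2: votes.** *Let a near active cell of age $0$, or one found in Step 5, lie outside $J$, and let $p'$ be the base of its colony. Then its Info is $F^*(a_{-1},a_0,a_1)\ne\bot$, with $a_j\in\{\eta^*(p'_j),\bot\}$.*

Its Info is the value of two votes. Both were cast in this column during the preceding work period, and at least one of them in an unspoiled round. If that vote used $a_j\ne\bot$, then by (S2) at least $3Q_0/4$ cells of the corresponding colony had Info $a_j$. Outside $J$, a non-vacant Info is only ever inherited within its column during a work period. So more than $Q_0/2$ of these cells had it at the start of the period, and $\eta^*(p'_j)=a_j$.

**Step 3: inert cells.** *Let $(x,t)$ be a near inert cell outside $Y$. Then $\eta^*(y,t-U_0)=e$ for all columns $y$ of its small class with $|y-x|\le2Q_0$.*

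The parents of a sound inert cell are inert. So it suffices to join $(x,t)$ to every point $(y,t-U_0)$ with $|y-x|\le3Q_0$ and $y\notin J$, by a chain of parents avoiding the island. If $(x,t)$ is earlier than the island, any chain will do. If $x\notin J$, descend column $x$, cross diagonally during $3Q_0$ steps in which the island is absent, and descend column $y$. In the remaining case $(x,t)$ is later than $Y$, and we can cross at once.

**Step 4: $p$ is sound in $\eta^*$.** If $\eta^*(p)\ne\bot$, then one of the more than $Q_0/2$ cells responsible lies outside the columns of $Y$. If it is active, apply Step 2. If it is inert, then by Step 3 all big parents of $p$ have state $e$.

**Step 5: attribution.** *For each near active cell $z$ outside $Y$, there is a big cell of its phase in $\mathrm{Win}^*(p)$, earlier than $p$.*

Trace $z$ back round by round, using Step 1. We must check that the trace can pass the spoiled rounds. If $z$ is earlier than the island, it does not meet them. If $z$ lies beside $Y$, it is far enough from $J$ for (S1) and two uses of (S3). If $z$ is later than $Y$, the trace passes through the whole round that starts two rounds after the first spoiled one. That round is unspoiled and yields a run of $m$ cells. Since $m>151+4$, we can move to a cell of this run at distance at least 3 from $J$, and use (S3) twice.

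Continue until the first rounds of two successive work periods have been passed. One of them is unspoiled. It yields a run of $m$ cells of age $0$, one of which is outside $J$. By Step 2, one of the big parents of its colony is a cell. The trace took at most $26Q_0+1$ rounds, and moved at most one column per round, apart from two moves within a run. So this big cell is within 29 big units of $z$ in space and within 4 in time.

**Step 6: healing.** Suppose that all big cells of $\mathrm{Win}^*(p)$ earlier than $p$ have the same class $\varphi$. By Steps 3 and 5, all near cells outside $Y$ are active with phase $\varphi$.

Let $Y'$ be $Y$ enlarged by 50 columns on each side and by 50 steps into the future. It has a set $J'$ of at most $h=300$ columns, and meets at most five consecutive rounds. Outside $Y'$, and within 14 big units of $p$, the points in the small class of $\varphi$ are lawful and clean. So they obey the rule, with compatible arguments. This has two consequences, valid up to the action (R4).

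- A run of $m$ cells present at the start of a round survives the round, with its Info and earlier votes, unless $Y'$ meets the run during that round.
- In a round that $Y'$ does not meet, every run of at least $m$ cells grows by one site at each end, and the views within the run are exact.

Call a colony *settled* if, with at most $h$ exceptions, its sites agree with its decoded state $s$. This means that they are cells of age $0$ with Info $s$, or are vacant if $s=\bot$. Consider one colony through one work period. Let $P$ be the union of this colony and its two neighbors.

*(i) If $Y'$ does not meet the period, then the sites of the colony end it all vacant or all with the same Info.*

After the first round, every cell of $P$ lies in a run of at least $m$ cells. So none is lost later, and the non-vacant Info values on $P$ do not change. If there are none, all votes in the colony are $\bot$. Otherwise a run meets $P$ and covers it within $3Q_0$ rounds. Then all cells of the colony have the same picture of $P$, and cast the same votes.

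*(ii) If the three colonies of $P$ start settled, with states $a_{-1},a_0,a_1$, then all sites of the middle one outside $J'$ end in agreement with $F^*(a_{-1},a_0,a_1)$.*

If all $a_j$ are vacant, this follows from Step 2. Otherwise cut each colony with $a_j\ne\bot$ into intervals of $m$ sites. At most $2h$ of them contain an exceptional site or meet $J'$. The others persist, so at least $Q_0-2hm\ge3Q_0/4$ sites keep the Info $a_j$. In a colony with $a_j=\bot$, at most $2h$ sites ever hold a non-vacant Info.

For $i=1,2,3$, consider the stretch of rounds from $(4i-3)Q_0$ to $4iQ_0$. The rectangle $Y'$ meets at most one of these stretches. In each of the other two, a persisting interval spreads over $P$ before the vote, so the whole middle colony votes $F^*(a_{-1},a_0,a_1)$. From the first of these votes on, each of its sites outside $J'$ lies in a run of $m$ cells disjoint from $J'$. Such a site keeps both votes until (R4). This proves (ii).

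In both cases the colony ends settled. Now let $p$ be clean, so that $\varphi$ is its class. Since $Y'$ meets at most two work periods, it misses one of the three that precede the period ending at $p$. Apply (i) to that period and (ii) to the later ones. It follows that $p$ obeys $F^*$. With Step 4, this proves (a).

**Step 7: trickle-down.** In the situation of (b), the set $Y'$ is empty and $\varphi$ is the class of the cells of $\zeta^*$. By (i), the five colonies around $p$ agree completely with $\zeta$ at the start of the current work period. Their cells persist and obey the rule, and there are no cells of other classes. Hence $\eta(p)=\zeta(p)$. ∎

## 7 Quantum gadgets

We argue with linear spans of operators. This spares us any separate treatment of probabilities or of the environment.

**Definition 7.1 (Runs).** Let $\mathcal A$ be a set of gates in a circuit, where identity gates count as gates. An *$\mathcal A$-run* is a linear combination of products in which each gate outside $\mathcal A$ is replaced by one of its Kraus operators, and each gate in $\mathcal A$ by an arbitrary operator on its qubits. Given a number $b$, call $\mathcal A$ *mild* if it fits into a $b\times b$ rectangle.

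**Lemma 7.2 (Gadgets).** *For every $b$ there is a $c$ such that the following exist for all $Q\ge c$ and $U\ge cQ$.*

- *A substitution $\sigma$ that assigns to each label an array of labels, of width $Q$ and height $U$. Its entries are computable in time polynomial in $\log(QU)$. The arrays of a gate, placed side by side, form a circuit, its* gadget.
- *A factorization of a* block *of $Q$ qubits as $\mathbb C^2\otimes\mathcal H$, with a nonzero subspace $\mathcal H_0\subseteq\mathcal H$. The factor $\mathbb C^2$ is the* logical qubit. *States in $\mathbb C^2\otimes\mathcal H_0$ are called* light.

*Every $\mathcal A$-run of a gadget, with $\mathcal A$ mild, has two properties.*

*(a) Its output is light in every block, whatever the input.*

*(b) On light inputs it equals $\sum_iA_i\otimes M_i$, where the $A_i$ are the Kraus operators of the gate, acting on the logical qubits.*

*Proof.* **Step 1: removing the geometry.** Each block has a fixed number of *register* qubits, at home positions $b+10$ apart. Its other qubits are spacers. We will give each gadget as a fixed sequence of gates on arbitrary register qubits of its blocks. To run it on the line, give each gate its own time slot. Move its other qubits by SWAPs next to its leftmost one, apply it, move them back, and wait $b+1$ steps. This takes $O(Q)$ steps per gate, and the labels are given by simple arithmetic. Pad with identity rows.

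Follow the qubits through the SWAPs, writing a faulty SWAP as a SWAP followed by an arbitrary operator. A mild set meets the active part of at most one slot. The register qubits not taking part in that slot's gate stay within two sites of home, so at most one of them is touched. Spacers influence nothing else.

It is therefore enough to allow one *fault*, which replaces one gate of the sequence by an arbitrary operator on its qubits and one further qubit. We may count $X$, CNOT and Toffoli as single gates. The register consists of *data* qubits and *work* qubits. Every procedure resets the work qubits it uses, so we need not track them afterwards. By linearity, we expand operators into Pauli operators and treat the terms separately.

**Step 2: sweeps.** Let $C\subseteq\mathbb F_2^\nu$ be a linear code. Give a word $u$ the cost $\sum_{j:\,u_j=1}(1+2^{-j})$, and let $\hat u$ be the cheapest word of $u+C$. It is unique and has least weight. Deleting a 1 from $\hat u$ leaves the cheapest word of its own coset, since otherwise $\hat u$ could be improved. A vector supported on the coset $u+C$ has *defect* $|\hat u|$.

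*Pass $j$* measures a basis of parity checks of $C$ into work qubits, computes the $j$th bit of $\hat u$ from the results, and adds it to qubit $j$. A *sweep* consists of the passes $1,\dots,\nu$. Without a fault, a pass does not increase the defect. A faultless sweep applies $X^{\hat u}$ and leaves defect $0$.

Call the passes *$\kappa$-safe* if a pass with a fault acts, on the vectors supported on each coset, as a combination of Pauli operators of weight at most $\kappa$, its work qubits aside. Then two sweeps with at most one fault leave defect at most $\kappa$, from any input. Indeed, the second sweep either is faultless or starts from defect $0$.

**Step 3: measuring checks.** For the repetition code, measure each check $Z_iZ_{i+1}$ by two CNOTs into a work qubit. A fault can reach only the two qubits of the current check, the further qubit, and qubit $j$. So these passes are 4-safe.

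To prepare a *cat*, reset some qubits, apply $H$ to each, and run two such sweeps. Without a fault the result is proportional to $|0\cdots0\rangle+|1\cdots1\rangle$, because it has defect $0$ and the passes commute with flipping all qubits. With a fault it has defect at most 4.

For a general $C$, measure a check $Z^f$ as follows. Prepare a cat with one qubit for each qubit of $f$, apply $CZ$ to corresponding pairs, apply $H$ to the cat qubits, and record their parity. With a fault, this acts on the data as a combination of operators $P$ and $PZ^f$, where $P$ is a Pauli operator of weight at most 5. Indeed, a defective cat contributes four and the further qubit one, while a fault after the preparation reaches at most two data qubits. On each coset $Z^f$ is a scalar, and faultless measurements do not disturb the data. Wrong records affect only qubit $j$. So these passes are 6-safe.

**Step 4: the code.** Let $\nu=2^{11}-1$. Let $C$ be the punctured Reed–Muller code, formed by the value tables of the polynomials of degree at most 5 on $\mathbb F_2^{11}\setminus\{0\}$. It has minimum distance 63 and contains the all-one word, and its dual is its even-weight subcode [16]. In particular, words of weight at most 31 are the cheapest in their cosets.

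Let $|\bar a\rangle$ be the normalized sum of the words of $C$ with parity $a$. On these states $H^{\otimes\nu}$ acts as the logical $H$. The vectors

$$X^uZ^v|\bar a\rangle,\qquad u=\hat u,\quad v=\hat v,\quad a\in\{0,1\},$$

form an orthonormal basis of the $\nu$ data qubits. This gives the factorization: $a$ is the logical qubit, while $u$, $v$ and the remaining qubits make up $\mathcal H$. The light subspace is defined by $|u|,|v|\le6$.

The *repair* consists of two sweeps, $H^{\otimes\nu}$, two sweeps, and $H^{\otimes\nu}$. The operator $H^{\otimes\nu}$ exchanges $u$ and $v$, and a faultless sweep leaves $v$ alone. By Step 2, a repair with at most one fault has light output for any input. Every gadget will end by repairing all its blocks, which gives (a).

If the input of the repair is $X^uZ^v\bar\psi$, with $\bar\psi$ a code state and $|u|,|v|\le20$, then the weights stay below 31 throughout. The output is then a combination of vectors $X^{u'}Z^{v'}\bar\psi$, with coefficients independent of $\psi$. So the logical state is unchanged.

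**Step 5: the gates.** It remains to say what precedes the repair, and to check (b).

For the identity, nothing does. For $H$ and SWAP, apply the gate to each data qubit, or to each corresponding pair. The weights grow by at most 2, so Step 4 applies.

For the reset, reset all data qubits. Since $2^{-\nu}\sum_vZ^v=|0\cdots0\rangle\langle0\cdots0|$, the result is a combination of vectors $X^uZ^v|\bar0\rangle$ with $|u|\le2$. The repair keeps $|u|\le8$, and $Z^v|\bar0\rangle$ depends only on the coset of $v$. So the logical qubit comes out as $|0\rangle$, which is (b).

For $Z$, $CZ$ and $CCZ$, first sweep each block. Then go through all choices of one data qubit from each block. For each choice, apply the gate to these qubits and sweep each block again. The product of these gates multiplies a basis state by $-1$ exactly when all blocks have odd parity, so it is the logical gate.

Let $\Delta$ be the product of the diagonal gates applied so far. The vector $\Delta\bar\psi$ is supported on $C$ in each block. We claim that the state is always a combination of vectors $X^uZ^v\Delta\bar\psi$ with weights at most 20 in each block, and with coefficients independent of $\psi$. Moving a diagonal gate past $X^u$ creates only a diagonal factor on the gate's own qubits, and none if $u=0$. A faultless sweep removes $u$ exactly. Hence at most two of the gates are faulty or meet a nonzero $u$. The input contributes weight 6, the fault 6, and these gates 2. This proves the claim, and Step 4 gives (b). ∎

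**Lemma 7.3 (Level reduction).** *Let $g^*$ be a circuit, $g=\sigma(g^*)$, and $\mathcal A$ a set of gates of $g$. Put a gate of $g^*$ into $\mathcal A^*$ if $\mathcal A$ is not mild in its gadget, or in a gadget of the preceding row that shares a block with it. Then on light inputs, every $\mathcal A$-run of $g$ is a sum of operators $M^*\otimes M$, where $M^*$ is an $\mathcal A^*$-run of $g^*$ on the logical qubits.*

*Proof.* Use induction on the rows, with the added claim that in each term, every block leaving a gadget in which $\mathcal A$ is mild is light. The added claim is Lemma 7.2(a). A gate outside $\mathcal A^*$ then has light inputs, and Lemma 7.2(b) applies to it. For a gate in $\mathcal A^*$, it suffices that every operator on its blocks is a sum of tensor products. ∎

## 8 Hierarchy

### 8.1 The automaton

Add to $G$ a state $e$ with $G(e,e,e)=e$. Add also a countdown, so that the given trajectory is defined from time $-200$ on. Put

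$$c_0=100U_0+51,\qquad b=2c_0+100,\qquad Q=Q_0q,\qquad U=U_0q^2.$$

For large $q$, Lemma 7.2 provides a substitution $\sigma$ for these values. We define $F$ by the equation

$$F=\mathrm{Cor}(\mathrm{Com}(F)), \tag{8.1}$$

where the inert states of $F$ are the states of $G$, with the transitions and labels of $G$.

Suppose that an active state of $F$ has address $i$ and age $a$. Suppose that its Info is an active state of $\mathrm{Com}(F)$ with address $i'$ and age $a'$, whose own Info contains the label $\gamma$. We give it the label found in $\sigma(\gamma)$ at position $(i'Q_0+i,\ a'U_0+a)$. All remaining states get the identity label. This defines $\lambda$.

Equation (8.1) has a solution. The state set on its right side depends only on $q$ and $G$, and has names of length $O(\log q)$. Evaluating the right side needs the text of the program $\pi$, to write it on the Work track, and one step of the fixed Turing machine. It never needs to run $\pi$. By Kleene's recursion theorem, there is therefore a program $\pi$ that, given $q$, evaluates the right side and $\lambda$ using its own text. It does so in time polynomial in $\log q$. We now fix $q$ large enough for all the requirements above and below.

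Let $\zeta_K$ be the given trajectory of $G$, extended periodically to the line, as a perfect medium with mesh $(Q^K,U^K)$. Expanding alternately by Sections 5 and 6 gives perfect media

$$\zeta_K,\ \zeta_{K-1/2},\ \zeta_{K-1},\ \dots,\ \zeta_0.$$

For integer $k$, the medium $\zeta_k$ has rule $F$ and mesh $(Q^k,U^k)$. Its labels at the times $0\le t<\tau=LU^K$ form a circuit $g_k$. By the definition of $\lambda$ we have $g_k=\sigma(g_{k+1})$.

The encoding sets the control registers to $\zeta_0(\cdot,0)$. It encodes each qubit $K$ times over by $\psi\mapsto\psi\otimes v_0$, with a fixed unit vector $v_0\in\mathcal H_0$. The decoding applies the factorization $K$ times and discards everything but the $n$ logical qubits.

### 8.2 Damage

**Definition 8.1 (Damage).** On $\mathbb Z_N\times\mathbb Z$ let

$$d_k\bigl((x,t),(x',t')\bigr)=\max\bigl(|x-x'|/Q^k,\ |t-t'|/U^k\bigr),$$

with $|x-x'|$ measured on the ring. For a set $E$ of faults put $D_0=E$ and

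$$D_{k+1}=\{p\in D_k:\ d_k(p,p')>40\text{ and }d_{k+1}(p,p')\le10\text{ for some }p'\in D_k\}.$$

Fix $E$. Let $\eta_0$ be any history of the control registers that equals $\zeta_0$ at times $t\le0$ and obeys $F$ outside $E$. Extend it periodically to the line, and decode it repeatedly to obtain $\eta_{1/2},\eta_1,\dots,\eta_K$. Each simulation looks back 50 of its big units, so no time before $-200U^K$ will matter.

**Lemma 8.2 (Lawfulness).** *For $k\le K$, a point $p$ with $d_k(p,D_k)>51$ is lawful in $\eta_k$. For $k<K$, a point more than 51 units of level $k+\frac12$ away from $D_{k+1}$ is lawful in $\eta_{k+1/2}$.*

*Proof.* The first statement is clear for $k=0$. Assume it for $k$, and let $p$ be as in the second. Every unlawful point of $\eta_k$ in the level $k+\frac12$ window of $p$ is within $d_k$-distance 51 of a point of $D_k$. These points of $D_k$ are within 51 units of level $k+\frac12$ from $p$, so they are not in $D_{k+1}$. Any two of them have $d_{k+1}$-distance at most $102/q\le10$, and hence $d_k$-distance at most 40. They occupy less than half of the ring, so the same holds on the line. The unlawful points thus fit into a square of side $40+102\le150$, and Lemma 6.1 applies.

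If $d_{k+1}(p,D_{k+1})>51$, then the second statement covers the whole level $k+1$ window of $p$. Lemma 5.1 now gives the first statement for $k+1$. ∎

**Lemma 8.3 (Trickle-down).** *Suppose $D_K=\emptyset$. If $p$ has time $t\ge0$ and $d_k(p,D_k)>c_0$ for all $k<K$, then $\eta_0(p)=\zeta_0(p)$.*

*Proof.* All points of $\eta_K$ are lawful, and $\eta_K=\zeta_K$ up to time $0$. By induction on time, the points off the lattice of $\zeta_K$ stay vacant, by soundness. The points on it are then clean and obey $F$. So $\eta_K=\zeta_K$.

For $j=0,\frac12,\dots,K$, let $\Omega_j$ consist of the points not later than $p$ and within 100 units of level $j$ from it. By Lemma 8.2 and the choice of $c_0$, the set $\Omega_{j+1/2}$ contains no unlawful point of $\eta_j$. It contains the big window of every point of $\Omega_j$. So, by Definition 4.3(b), the equality $\eta_{j+1/2}=\zeta_{j+1/2}$ on $\Omega_{j+1/2}$ implies $\eta_j=\zeta_j$ on $\Omega_j$. Descend from $K$ to $0$. ∎

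Let $\mathcal A_0$ consist of those gates of $g_0$ that, in their row $t$, contain a site $x$ with $\eta_0(x,t)\ne\zeta_0(x,t)$ or $(x,t+1)\in E$. Put $\mathcal A_{k+1}=\mathcal A_k^*$, as in Lemma 7.3.

**Lemma 8.4 (No faults at the top).** *If $D_K=\emptyset$, then $\mathcal A_K=\emptyset$.*

*Proof.* Place a gate of $g_k$ with leftmost qubit $x$ and row $t$ at the point $(xQ^k,tU^k)$. We show that for each gate of $\mathcal A_k$ there is a $j$, with $k\le j\le K$, such that the gate is within $d_j$-distance

$$c_0+3+6\sum_{i=1}^k2^{i-j}\ \le\ c_0+15$$

of $D_j$. For $k=K$ this gives the lemma. For $k=0$ it follows from Lemma 8.3.

A gate of $\mathcal A_{k+1}$ has within $d_{k+1}$-distance 5 two gates of $\mathcal A_k$ that lie in one gadget, at $d_k$-distance more than $b-2$ from each other. Here $n\ge8$ ensures that distances inside a gadget are ring distances. If the claim holds for one of the two with $j\ge k+1$, we keep this $j$; the distance grows by at most $5\cdot2^{k+1-j}$.

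Otherwise both are within $d_k$-distance $c_0+15$ of points of $D_k$. These two points have $d_k$-distance more than $b-2-2(c_0+15)>40$. Their $d_{k+1}$-distance is at most 4, since $q$ is large. So they belong to $D_{k+1}$, and the claim holds with $j=k+1$. ∎

### 8.3 High-level damage is rare

**Lemma 8.5 (Damage bound).** *There is an $\varepsilon_0>0$, depending only on $Q$ and $U$, with the following property. If $\varepsilon\le\varepsilon_0$ and $\theta=nL(\varepsilon/\varepsilon_0)^{2^K}\le1/2$, then*

$$\Bigl\|\sum_{E:\ D_K(E)\ne\emptyset}V_E\Bigr\|\le4\theta.$$

*Proof.* A *$0$-witness* with root $p$ is the set $\{p\}$. A *$(k+1)$-witness* with root $p$ is the union of $k$-witnesses with roots $p$ and $p'$, where $d_k(p,p')>40$ and $d_{k+1}(p,p')\le10$. Thus $p\in D_k(E)$ exactly if $E$ contains a $k$-witness with root $p$. By induction, a $k$-witness lies within $d_k$-distance 20 of its root. So $k$-witnesses whose roots are more than 40 apart are disjoint, and a $k$-witness has $2^k$ points.

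Let $f(E)$ be the indicator of $D_K(E)\ne\emptyset$. By Möbius inversion,

$$f(E)=\sum_{I\subseteq E}c_I,\qquad c_I=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}f(I'),\qquad |c_I|\le2^{|I|}.$$

If some point of $I$ lies in no $K$-witness contained in $I$, then $f(I')$ does not depend on whether $I'$ contains that point, and $c_I=0$. By Definition 2.3(b), the norm in question is therefore at most $\sum_I(2\varepsilon)^{|I|}$, summed over the nonempty unions $I$ of $K$-witnesses.

We count such sets $I$ of size $s$. Put $R_0=I$. For $1\le k\le K$, let $R_k$ be a maximal subset of $D_k(I)$ with mutual $d_k$-distances above 40. Disjointness gives $|R_k|\le s/2^k$. Every point of $I$ lies in a $k$-witness contained in $I$, and hence within $d_k$-distance 60 of $R_k$.

Write $y=s/2^{k-1}$ and $M=121^2(QU)^k$. Given $R_k$, the set $R_{k-1}$ has at most $y$ elements, chosen from a known set of at most $My$ points. The number of such choices is at most $M^y(1+1/M)^{My}\le(3M)^y$. Multiplying over $k$, we find that $s$ and $R_K$ leave at most $\Lambda^s$ possibilities for $I$, where

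$$\Lambda=(3\cdot121^2)^2(QU)^4.$$

If $|R_K|=\rho$, there are at most $(N\tau)^\rho$ choices of $R_K$, and $s\ge\rho2^K$. Put $\varepsilon_0=1/(2\Lambda QU)$. Then $2\Lambda\varepsilon\le1/2$, and $N\tau=nL(QU)^K\le nL(QU)^{2^K}$. So the sum is at most

$$\sum_{\rho\ge1}(N\tau)^\rho\sum_{s\ge\rho2^K}(2\Lambda\varepsilon)^s\ \le\ 2\sum_{\rho\ge1}\theta^\rho\ \le\ 4\theta.\qquad∎$$

### 8.4 Proof of the results

*Proof of Theorem 3.1.* We may assume $\theta<1/8$, since otherwise (3.1) is trivial. Let $E$ satisfy $D_K(E)=\emptyset$. Expand each fault operator in $V_E$ into matrix units on the control registers, tensored with operators on the qubits. After the encoding, each nonzero term determines a history $\eta_0$ as in Section 8.2.

In such a term, the gates of $g_0$ outside $\mathcal A_0$ are executed properly. All other executed gates, and all faults, act on qubits of gates in $\mathcal A_0$. So the operator on the qubits is an $\mathcal A_0$-run of $g_0$. Apply Lemma 7.3 $K$ times. The term becomes a sum of $\mathcal A_K$-runs of $g_K$, each tensored with a vector of the discarded systems. By Lemma 8.4 the set $\mathcal A_K$ is empty. Since $g_K$ has no resets, each of these runs is a multiple of $W$.

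Let $V'$ be the isometry formed by the encoding, $V$ and the $K$ factorizations. Summing over $E$ and using Lemma 8.5, we obtain a vector $v$ with

$$\|V'-W\otimes v\|\le4\theta.$$

Then $\bigl|\|v\|-1\bigr|\le4\theta$, so $V'$ is within $8\theta$ of the isometry $W\otimes v/\|v\|$. The corresponding channels are within $16\theta$ in diamond norm, and discarding systems does not increase this distance. ∎

*Proof of Corollary 3.3.* In Lemma 7.3, add the first row of $g^*$ to $\mathcal A^*$. The proof then needs no assumption on the input. The claim in the proof of Lemma 8.4 now holds for the gates of $\mathcal A_k$ outside rows $0$ and $1$. Indeed, these two rows lie in the first row of gadgets, so they affect only rows $0$ and $1$ of the next level. Hence $\mathcal A_K$ is confined to rows $0$ and $1$. Because of the resets in row $2$, every $\mathcal A_K$-run has its range in the line spanned by $W|0\cdots0\rangle$. Finish as above. ∎

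## 9 Some open problems

**Continuous time.** Our automaton has a global tick, although it is never told the time. The classical automaton of [11] also works asynchronously. The quantum analogue would be a time-independent, translation-invariant local Lindbladian. Outside thermal equilibrium, such a memory is listed in [7] as unproved in every dimension; [8] outlines an approach in dimension two. Our proof does not cover this case. It treats a region with a shifted clock as debris, whereas without a global tick two healthy regions can drift apart.

**Self-organization.** The control registers start in a hierarchical configuration. Can a computation start from a homogeneous one, apart from its input, as in [11]?

**Rate and lifetime.** Can a ring of $N$ sites keep a number of qubits proportional to $N$? How close to 1 can the exponent $\alpha$ be? Our local dimension is enormous, and our threshold and exponent are tiny. We have made no attempt to improve them.
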